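# Circle actions on moduli spaces of Higgs bundles and a non-abelian Noether–Lefschetz theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each complex structure on a closed surface defines a circle action on the character variety of a complex semisimple group, with moment map the squared $L^2$ norm of the Higgs field. We study all these actions together. When the genus is large compared with the group, they generate a group which is transitive on the real Zariski dense representations of each topological type. It is also transitive on the Zariski dense Hitchin representations.

We deduce a Noether–Lefschetz theorem for character varieties. Suppose that the group is simple and the curve is very general of large genus. An irreducible invariant subvariety defined over $\overline{\mathbb Q}$ which contains a Zariski dense representation is then a whole component or a single unitary point.

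## 1. Introduction

The character variety of a closed oriented surface $S$ is a topological object, but each complex structure $J$ on $S$ gives it an extra symmetry. The choice of $J$ turns a reductive representation of $\pi_1S$ into a Higgs bundle $(E,\Phi)$, and the rotations $\Phi\mapsto e^{i\theta}\Phi$ define a circle action $R_J$. In Simpson's theory [S1] this action plays the role of the Hodge structure on non-abelian cohomology. In this paper we let $J$ vary and ask what all these actions preserve.

The abelian case is classical. On $H^1(S,\mathbb R)$ the circle actions generate the whole symplectic group. This group is transitive on non-zero vectors, and the cohomology of a very general curve has no proper non-zero rational sub-Hodge structure. The non-abelian versions are two problems: to find the orbits of the group generated by the $R_J$, and to find the algebraic subvarieties which are invariant for a very general $J$. We solve both on the real Zariski dense locus, for every complex semisimple group of adjoint type, in large genus.

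Our main tool is the function $f_J=\|\Phi\|^2$, which Hitchin [H1] showed to be a moment map for $R_J$. The symplectic form involved does not depend on $J$. Both problems therefore reduce to showing that the differentials $df_J$ span the cotangent space.

Several special cases are known. On Teichmüller space the rotations are the landslides of Bonsante, Mondello and Schlenker [BMS], who proved that one landslide joins any two points. In rank one, Arapura [Ar] and Simpson [S2] showed that irreducible subvarieties stable under scaling of the Higgs field are unitary translates of subtori. In higher rank, Landesman and Litt [LL1] treated subvarieties of dimension zero: a local system of small rank which is fixed for every $J$ is unitary. The locus of curves on which a given point is fixed is studied in [HSYZ], and the dependence of $f_J$ on $J$ in [CTW, H3]. Lam [Lam] has proposed special families of pointed curves which should carry extra invariant subvarieties. We know of no earlier transitivity theorem in higher rank, and of no classification there in positive dimension.

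We now outline the contents and state the results. Let $G$ be a connected complex semisimple group with trivial centre, $\mathcal R=\mathcal R(G)$ its character variety, and $\mathcal T$ the Teichmüller space of $S$. Section 2 recalls the basic facts about these spaces, including the decomposition of $\mathcal R$ into components $\mathcal R_c$, $c\in\pi_1G$. We call a representation *$\mathbb R$-dense* if its image is Zariski dense in $G$ regarded as a real algebraic group.

In Section 3 we prove that, in large genus, a Zariski dense representation takes generic values on handles. This uses the theorem of Landesman and Litt on finite mapping class group orbits [LL2], and needs no discreteness. In Section 4 we show that $df_J$ tends, after rescaling, to the differential of a length function as $J$ degenerates. Section 5 analyses the lengths of the curves in a generic handle. These results are combined in Section 6, where we obtain a number $g_0(G)$ such that the following hold in genus $g\ge g_0(G)$.

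**Theorem A** (Theorems 6.1 and 6.2). *Let $U\subset\mathcal T$ be open and non-empty.*

1. *At every $\mathbb R$-dense representation, the differentials $df_J$, $J\in U$, span the real cotangent space.*
2. *Two $\mathbb R$-dense representations are related by finitely many rotations $R_J^\theta$, $J\in U$, if and only if they have the same invariant $c\in\pi_1G$.*
3. *If $G$ is simple, any two Zariski dense representations in a Hitchin component of its split form are related by finitely many such rotations.*

**Theorem B** (Theorem 6.5 and Corollary 6.6). *Let $J$ lie outside a certain countable union of proper real analytic subsets of $\mathcal T$. Let $Z\subset\mathcal R$ be an irreducible closed subvariety, defined over $\overline{\mathbb Q}$, which contains a Zariski dense representation. Then $Z$ is invariant under $R_J$ if and only if there is a decomposition $G=G'\times G''$ for which*
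$$Z=\mathcal R_c(G')\times\{\rho''\},$$
*where $\rho''$ has relatively compact image.*

Some hypothesis on the genus is necessary (Remark 6.7), but our $g_0(G)$ is very large and surely far from optimal. We do not classify subvarieties which miss the Zariski dense locus. Nor do we treat components of real forms other than Hitchin components, because our argument needs many simple curves with loxodromic holonomy.

## 2. Representations and Higgs bundles

### 2.1. Spaces of representations

Let $S$ have genus $g\ge4$ and put $\pi=\pi_1S$. Write $G=\prod G_i$ with each $G_i$ simple, and let $\langle\ ,\ \rangle$ be the real part of the Killing form of $\mathfrak g$. The affine variety $\mathcal R$ parametrizes conjugacy classes of reductive representations $\pi\to G$. By a theorem of Li [Li], the subset $\mathcal R_c$ with obstruction class $c\in\pi_1G$ is non-empty and irreducible.

**Definition 2.1.** We denote by $\mathcal R^*\subset\mathcal R$ the set of Zariski dense representations, and by $\mathcal R^\circ\subset\mathcal R^*$ the set of $\mathbb R$-dense ones.

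The set $\mathcal R^*$ is Zariski open (see Lemma 3.2). It is smooth, with tangent space $H^1(S,\mathfrak g_\rho)$, and carries the real symplectic form $\omega(u,v)=\int_S\langle u\wedge v\rangle$ of [Go].

**Lemma 2.2.**

1. *A representation $\rho=(\rho_i)\in\mathcal R^*$ fails to be $\mathbb R$-dense if and only if $\rho_i=\tau\circ\rho_j$ for some $i,j$, possibly equal, and some antiholomorphic isomorphism $\tau:G_j\to G_i$.*
2. *Each $\mathcal R_c\cap\mathcal R^\circ$ is open, non-empty and connected.*

*Proof.* The representation $\rho$ is $\mathbb R$-dense exactly when $(\rho,\bar\rho)$ is Zariski dense in $G\times\bar G$. So (1) is Goursat's lemma.

For (2), let $x,y$ generate a Zariski dense subgroup of $G$. Assign the values $(x,y)$ and $(y,x)$ to the first two standard pairs of generators. On the other pairs use a representation of class $c$ in genus $g-2$. This shows that $\mathcal R_c\cap\mathcal R^*$ is non-empty, so it is a connected complex manifold. There are finitely many $\tau$ up to inner automorphisms. Each condition $[\rho_i]=[\tau\circ\rho_j]$ defines a closed real submanifold of codimension at least two, and removing these does not disconnect. ∎

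For simple $G$, let $G_{\mathbb R}$ be the split real form and $\mathcal H$ a Hitchin component [H2]. We use two facts about $\rho\in\mathcal H$.

- Every non-trivial element of $\pi$ has *positive hyperbolic* image, that is, conjugate in $G_{\mathbb R}$ to the exponential of a regular element of a split Cartan subalgebra [La, FG].
- The Lie algebra of the Zariski closure of $\rho(\pi)$ lies in one of finitely many conjugacy classes. This is due to Guichard and Sambarino [Sa].

**Lemma 2.3.** *If $g>\dim G$, the Zariski dense locus $\mathcal H^*\subset\mathcal H$ is open and connected.*

*Proof.* Put $d=\dim G$. A component of the preimage of $\mathcal H$ in $\operatorname{Hom}(\pi,G_{\mathbb R})$ is a manifold of dimension $(2g-1)d$. A representation in it which is not Zariski dense can be conjugated into one of finitely many proper algebraic subgroups, namely the normalizers of the Lie algebras above. Such representations lie in a semialgebraic set of dimension at most $2g(d-1)+d$, hence of codimension at least two. Openness follows from Lemma 3.2. ∎

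### 2.2. The circle action

Let $\mathbb X=G/K$ be the symmetric space of $G$. For $J\in\mathcal T$ and $\rho\in\mathcal R$ there is an equivariant harmonic map $u:\widetilde S\to\mathbb X$, and it minimizes energy [Co, Do]. It splits the flat connection as $\nabla+\psi$, where $\psi=\Phi+\Phi^*$ is the derivative $du$ regarded as a $\mathfrak g_\rho$-valued form. The rotation $R^\theta_J(\rho)$ is the holonomy of the flat connection
$$\nabla+e^{i\theta}\Phi+e^{-i\theta}\Phi^*=\nabla+(\cos\theta)\,\psi-(\sin\theta)*\psi. \tag{2.1}$$
The action is smooth on $\mathcal R^*$. Up to sign it is generated by the vector field
$$\xi_J(\rho)=[*\psi]\in H^1(S,\mathfrak g_\rho).$$
If the closed form $\eta$ represents $w\in H^1(S,\mathfrak g_\rho)$, then
$$\omega(\xi_J,w)=\pm\int_S\langle\psi\wedge*\eta\rangle. \tag{2.2}$$
By [H1], this is a fixed non-zero multiple of $df_J(w)$.

**Proposition 2.4.**

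1. *For $\rho\in\mathcal R^*$, the map $J\mapsto\xi_J(\rho)$ is real analytic.*
2. *Let $L$ be the real Zariski closure of the image of $\rho\in\mathcal R$. Then $R_J^\theta(\rho)$ is conjugate into $L$, and $[*\psi]$ lies in $H^1(S,\mathfrak l_\rho)$. In particular $\mathcal R^*$, $\mathcal R^\circ$ and $\mathcal H^*$ are invariant.*

*Proof.* (1) An element of the kernel of the linearized harmonic map equation is a flat section of $\mathfrak g_\rho$, and so vanishes. The analytic implicit function theorem therefore applies; compare [Sl2].

(2) The group $L$ is reductive, and $u$ can be chosen with values in its symmetric space. Then (2.1) is an $L$-connection. For the last assertion, apply this to $R_J^{\theta}$ and its inverse, and use continuity in $\theta$. ∎

## 3. Handles

### 3.1. Systems of handles

Let $F_n$ be the free group on $a_1,b_1,\dots,a_n,b_n$, and put $[a,b]=aba^{-1}b^{-1}$. Let $\Gamma_n$ be the group of automorphisms fixing $\prod[a_i,b_i]$. By the Dehn–Nielsen theorem, $\Gamma_n$ is the mapping class group of a surface of genus $n$ with one boundary component.

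A *system* is the image of the sequence $((a_1,b_1),\dots,(a_n,b_n))$ under an element of $\Gamma_n$, and its terms are *handles*. A block of $m$ consecutive handles generates a copy of $F_m$, and may be replaced by any system of that copy. Direct substitution shows that the following moves take systems to systems. The last two act on adjacent handles $h=(a,b)$ and $h'=(a',b')$.

- **(M1)** $(a,b)\mapsto(ab^{\pm1},b)$ or $(a,ba^{\pm1})$.
- **(M2)** $(h,h')\mapsto(h',\,c^{-1}hc)$, where $c=[a',b']$.
- **(M3)** $(h,h')\mapsto\big((ay^{-1},yby^{-1}),\,(b^{-1}a',b')\big)$, where $y=b^{-1}a'b'a'^{-1}$.

The same formulas act on tuples of elements of any group. By (M2), any subsequence of a system can be brought to the front without being changed.

Call $x$ a *slider* of $h$ if it is the second entry of a handle obtained from $h$ by moves (M1). These moves lead from $(a,b)$ to $(ab,a^{-1})$ and to $(b^{-1},ba)$. In particular $b$, $ba$ and $a^{-1}$ are sliders. Combining the three moves gives the following operation.

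**Sliding.** If $h$ precedes $(a',b')$ in a system and $x$ is a slider of $h$, there is a system containing $(x^{-1}a',b')$ in the position after that of $h$. The handles before $h$ are unchanged.

**Theorem 3.1.** *Let $H$ be a connected perfect complex linear algebraic group. There is a number $g_1(H)$ with the following property. If $g\ge g_1(H)$ and $\rho:F_g\to H$ has Zariski dense image, then the tuples $(\rho(h_1),\rho(h_2))$, as $(h_1,\dots,h_g)$ runs over all systems, are Zariski dense in $H^4$.*

The existence of Zariski dense mapping class group orbits in character varieties is known; see [Ba]. We need a statement about *every* Zariski dense $\rho$. The proof uses the following result.

**Theorem** (Landesman–Litt [LL2, Theorem 1.2.1]). *Let $\Sigma$ be a surface of genus $m$ with finitely many punctures. Suppose that the conjugacy class of a representation $\pi_1\Sigma\to\mathrm{GL}_r(\mathbb C)$ has finite orbit under the mapping class group. If $r<\sqrt{m+1}$, the representation has finite image.*

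### 3.2. Three lemmas

**Lemma 3.2.** *For $H$ as in Theorem 3.1, generating a Zariski dense subgroup is a Zariski open condition on tuples. There is a number $k_0$ such that every set generating a Zariski dense subgroup has a subset of at most $k_0$ elements which does so.*

*Proof.* Let $H_i$ be the simple adjoint quotients of $H$. By Jordan's theorem, the irreducible representations of the finite subgroups of $H_i$ have bounded dimension. Choose an irreducible $H_i$-module $V_i$ of larger dimension, and put $V=\mathfrak h\oplus\bigoplus V_i$.

We claim that a subgroup $\Delta$ is Zariski dense if and only if it has the same linear span in $\operatorname{End}V$ as $H$. Suppose that the spans agree. Then the Lie algebra of the closure of $\Delta$ is an ideal of $\mathfrak h$. If this ideal were proper, $\Delta$ would have finite image in some $H_i$, because $\mathfrak h$ is perfect. But $\Delta$ acts irreducibly on $V_i$, a contradiction. The converse is clear.

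The span of $\Delta$ is the algebra generated by its generators. Both assertions follow, with $k_0=(\dim V)^2$. ∎

**Lemma 3.3.** *There is a number $r(d)$ such that every infinite linear algebraic group $Q$ of dimension at most $d$, over an algebraically closed field of characteristic zero, has a representation of dimension at most $r(d)$ with infinite image.*

*Proof.* We are done if the adjoint representation has infinite image. Otherwise $Q^0=U\times T$, with $U$ a vector group and $T$ a torus. If $U\ne1$, then $Q/T$ is a semidirect product of $U$ and a finite group, and we use its affine action on $U$.

If $U=1$, the centralizer $C$ of $T$ has index bounded in terms of $d$, by Minkowski's theorem on finite subgroups of $\mathrm{GL}_d(\mathbb Z)$. Take an irreducible representation of $C$ on which $T$ acts non-trivially, and induce its determinant to $Q$. ∎

The next lemma adapts the stabilization argument of Dunfield and Thurston [DT].

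**Lemma 3.4.** *Let $\Lambda$ be a finite group with an abelian normal subgroup $A$ of index at most $j$, generated by $n$ elements. If $m\ge2j^3+n+4$, then for every homomorphism $F_m\to\Lambda$ there is a system with four handles of value $(1,1)$.*

*Proof.* First work in $\Lambda/A$. Among any $2j^3$ handles, $2j$ have the same value $(\alpha,\beta)$. We modify the last of these by sliding, using each earlier one at most once and starting with the nearest.

At most $j-1$ sliders of value $\alpha^{-1}$ change its value to $(1,\beta)$. Moves (M1) change this to $(\beta^{-1},1)$. At most $j-1$ sliders of value $\beta$ then change it to $(1,1)$. Bring this handle to the front and repeat with the remaining handles. We obtain $n+4$ consecutive handles with values in $A$.

On their block the homomorphism factors through $n$ integral linear forms on homology. The group $\Gamma_q$ surjects onto $\mathrm{Sp}_{2q}(\mathbb Z)$, which is transitive on primitive vectors. So we can arrange, for $i=1,\dots,n$ in turn, that the $i$th form vanishes on all but the first $i$ handles. The last four handles of the block are then trivial. ∎

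### 3.3. Proof of Theorem 3.1

Put $d=\dim H$ and embed $H$ in $\mathrm{GL}_n$. Let $j$ be the Jordan constant of $\mathrm{GL}_n$, and set
$$m=\max\{r(d)^2,\ 2j^3+n+4\},\qquad g_1=k_0+(2d+1)(m+1).$$

Let $W_q\subset H^{2q}$ be the Zariski closure of the set of tuples $(\rho(h_1),\dots,\rho(h_q))$, taken over all systems. It is stable under the moves, and it projects into $W_{q'}$ for $q'\le q$. We must show that $W_2=H^4$.

Let $W^0$ be an irreducible component, containing $\rho$, of the Zariski closure of $\rho\circ\Gamma_g$ in $\operatorname{Hom}(F_g,H)$. A subgroup of finite index in $\Gamma_g$ preserves $W^0$. Let $\sigma:F_g\to H(\Omega)$ be the generic point of $W^0$, where $\Omega$ is an algebraic closure of $\mathbb C(W^0)$.

*Step 1: independent handles.* By Lemma 3.2 and (M2), there is a system whose first $k_0$ handles generate a Zariski dense subgroup under $\rho$. The same then holds under $\sigma$.

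For $i=k_0+1,\dots,g$ in turn, change the system of the block $h_i,\dots,h_g$ so as to maximize the transcendence degree $e_i$ of $\sigma(h_i)$ over the field generated by $\sigma(h_1),\dots,\sigma(h_{i-1})$. Since $h_{i+1}$ was a candidate at stage $i$, we have $2d\ge e_i\ge e_{i+1}\ge0$. Hence there is $k\ge k_0$ such that
$$e_{k+1}=\dots=e_{k+m+1}=:e.$$

Let $\mathbb K\subset\Omega$ be the algebraic closure of the field generated over $\mathbb C$ by $\sigma(h_1),\dots,\sigma(h_k)$. For a tuple $x$ in $F_g$, let $Y(x)$ be the irreducible $\mathbb K$-variety with generic point $\sigma(x)$. From now on write $h_{k+i}=(a_i,b_i)$ for $1\le i\le m+1$. The choice of system gives two properties.

- Every handle $h$ of the block $h_{k+1},\dots,h_{k+m+1}$ has $\dim Y(h)\le e$.
- $Y(h_{k+1},\dots,h_{k+m+1})=\prod_iY(h_{k+i})$, and each factor has dimension $e$.

Both persist under moves (M1).

*Step 2: the factors are products of cosets.* Let $N\subset H_{\mathbb K}$ be the subgroup generated by the sets $Y(x)Y(x)^{-1}$, where $x$ runs over the sliders of $h_{k+1},\dots,h_{k+m}$. It is closed and connected [Bo, 2.2].

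Let $x$ be such a slider, and let $(a',b')$ be obtained from $h_{k+m+1}$ by moves (M1). Then $(x^{-1}a',b')$ is a handle of the block. By independence, the irreducible variety $Y(x^{-1}a',b')$ contains $(t^{-1},1)\cdot Y(a',b')$ for every $t\in Y(x)$. It has dimension at most $e$, so all these translates coincide. Thus $Y(a',b')$ is stable under left multiplication by $N$ in the first coordinate.

Taking $a'=b_{m+1}^{-1}$ gives $\dim Y(b_{m+1})\ge\dim N$. Taking $(a',b')=h_{k+m+1}$ shows that the non-empty fibres of $Y(h_{k+m+1})\to Y(b_{m+1})$ have dimension at least $\dim N$. Hence $e\ge2\dim N$.

Now let $i\le m$, and choose a $\mathbb K$-point $(\alpha_i,\beta_i)$ of $Y(h_{k+i})$. The variety $Y(b_i,b_ia_i)$ has dimension $e$ and lies in $N\beta_i\times N\beta_i\alpha_i$. It is therefore equal to this product. Since $a_i^{-1}=(b_ia_i)^{-1}b_i$ is a slider,
$$(\beta_i\alpha_i)^{-1}N\beta_i\subset Y(a_i^{-1})\subset N\alpha_i^{-1}.$$
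So $\beta_i\alpha_i$ normalizes $N$. The same argument for the handle $(a_i,b_ia_i^{-1})$ shows that $\beta_i$ normalizes $N$. Consequently $Y(h_{k+i})=N\alpha_i\times N\beta_i$.

Let $P$ be the closure of the group generated by $N$ and all the $\alpha_i,\beta_i$. These elements define a homomorphism $\bar\sigma:F_m\to P/N$ with Zariski dense image. We have shown that $Y=Y(h_{k+1},\dots,h_{k+m})$ is the variety of all lifts of $\bar\sigma$ to $P$.

*Step 3: the group $P/N$ is finite.* Let $\Gamma_m$ act on the block $h_{k+1},\dots,h_{k+m}$, fixing the other handles. A subgroup of finite index preserves $W^0$, and hence the closure $W'$ of its projection to the first $k+m$ handles.

The variety $Y$ is one of the finitely many irreducible components of the geometric generic fibre of the projection of $W'$ to the first $k$ handles. So a subgroup of finite index in $\Gamma_m$ preserves $Y$, and therefore fixes $\bar\sigma$.

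The field $\mathbb K$ is abstractly isomorphic to $\mathbb C$, and $r(d)<\sqrt{m+1}$. If $P/N$ were infinite, Lemma 3.3 would contradict the theorem of Landesman and Litt.

*Step 4: trivial handles.* We now know that $N=P^0$. Some finite subgroup of $P$ surjects onto $P/N$ [BS, Lemme 5.11]. By Jordan's theorem, $P/N$ therefore satisfies the hypothesis of Lemma 3.4. After a change of system in the block, four handles are trivial under $\bar\sigma$. So $Y$ contains a point at which those four handles equal $(1,1)$.

Put $z=(\sigma(h_1),\dots,\sigma(h_k))$. Since $\{z\}\times Y\subset W_{k+m}$, moves (M2) and projection give
$$\big(z,(1,1),(1,1),(1,1),(1,1)\big)\in W_{k+4}(\mathbb K).$$

*Step 5: conclusion.* A pair $(x,1)$ has trivial commutator. By (M2) and its inverse, it can be moved past any other pair without changing either. Moreover, (M3) takes $((a,b),(x,1))$ to $((ab,b),(b^{-1}x,1))$, and (M1) then restores $(a,b)$.

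Thus we can multiply $x$ on the left by $b^{\pm1}$ and leave everything else unchanged. Using the slider $a^{-1}$, we can do the same with $a^{\pm1}$. The entries of $z$ generate a Zariski dense subgroup, so
$$\big(z,(x_1,1),\dots,(x_4,1)\big)\in W_{k+4}(\mathbb K)\qquad\text{for all }x_i\in H(\mathbb K).$$

Moves (M1) turn $(x,1)$ into $(1,x)$. The move (M3) turns $((1,u^{-1}),(1,v))$ into a tuple whose second pair is $(u,v)$. We can therefore produce two arbitrary pairs and bring them to the front. Hence $W_2=H^4$. ∎

## 4. The energy at the boundary of Teichmüller space

Let $T\subset G$ be a maximal torus stable under the Cartan involution. Let $\mathfrak a\subset\mathfrak t$ be the subspace on which the roots are real, and $\lambda:G\to\mathfrak a$ the Jordan projection. An element is *loxodromic* if its Jordan projection is regular. The loxodromic elements form an open set on which $\lambda$ is real analytic.

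Slegers [Sl1] used long cylinders to recover lengths from energies. We need a version of this for first derivatives.

**Proposition 4.1.** *Let $\rho\in\mathcal R^*$, and let $\gamma$ be a non-separating simple loop with $\rho(\gamma)$ loxodromic. Suppose that $\rho(\pi_1(S\smallsetminus\gamma))$ is Zariski dense. Then there are $J_t\in\mathcal T$ such that, for every $w\in H^1(S,\mathfrak g_\rho)$,*
$$\lim_{t\to\infty}\tfrac1t\,\omega(\xi_{J_t},w)=\pm\tfrac12\,\partial_w\|\lambda(\rho(\gamma))\|^2 .$$

*Proof.* We may assume that $A=\rho(\gamma)$ lies in $T$ and that $v=\lambda(A)$ is the $\mathfrak a$-part of $\log A$. Put $\ell=\|v\|$. The isometry $A$ has translation length $\ell$, and its axes are the lines parallel to $v$ in the flat $\mathbb F=T\cdot o\subset\mathbb X$.

Choose a metric on $S$ which is a flat cylinder of circumference one near $\gamma$. Let $S'$ be the surface cut along $\gamma$. Define $J_t$ by inserting the cylinder $C_t=[0,t]\times\mathbb R/\mathbb Z$, with coordinates $(s,y)$. Let $u_t$ be the harmonic map.

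There are equivariant maps which are independent of $t$ on $S'$ and equal $\exp(yv)\cdot o$ on $C_t$. Hence $\int|du_t|^2\le t\ell^2+C$. Every curve $c$ with $c(y+1)=Ac(y)$ satisfies $E(c):=\int_0^1|c'|^2\ge\ell^2$. Therefore
$$\int_{S'}|du_t|^2+\int_{C_t}|\partial_su_t|^2+\int_0^t\big(E(u_t(s,\cdot))-\ell^2\big)\,ds\le C, \tag{4.1}$$
and each term is non-negative.

By (4.1), the energy on $S'$ together with two collars of length one is bounded. Since $\mathbb X$ has non-positive curvature, the Bochner formula bounds $|du_t|$ uniformly on $S'$. So generators of $\pi_1S'$ move the image of a base point by a bounded amount. A Zariski dense group fixes no point at infinity of $\mathbb X$. It follows that $u_t$ is uniformly bounded on a compact fundamental domain for $S'$.

The distance to $\mathbb F$ is convex and $A$-invariant, so its composition with $u_t$ is subharmonic on $C_t$. By the maximum principle it is bounded by a constant $R$ independent of $t$.

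The twisted $H^1$ of the cylinder is $\mathfrak g/(\operatorname{Ad}A-1)\mathfrak g\cong\mathfrak t$. We can therefore represent $w$ by a form which equals $\zeta\,dy$ on the cylinder, with $\zeta\in\mathfrak t$. Then $\frac12\partial_w\|\lambda\|^2=\pm\langle v,\zeta\rangle$. Let $\zeta^*$ be the Killing field of $\zeta$, and put
$$I(c)=\int_0^1\langle c'(y),\zeta^*(c(y))\rangle\,dy.$$
The contribution of $S'$ to (2.2) is bounded, so
$$\pm\omega(\xi_{J_t},w)=\int_0^tI(u_t(s,\cdot))\,ds+O(1). \tag{4.2}$$

We claim that for each $\varepsilon>0$ there is $C_\varepsilon$ such that
$$|I(c)-\langle v,\zeta\rangle|\le\varepsilon+C_\varepsilon\,(E(c)-\ell^2) \tag{4.3}$$
for all equivariant curves within distance $R$ of $\mathbb F$. The field $\zeta^*$ is $T$-invariant, hence bounded on this neighbourhood, and so $|I(c)|\le C'E(c)^{1/2}$. It thus suffices to show that $I(c_n)\to\langle v,\zeta\rangle$ whenever $E(c_n)\to\ell^2$.

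After translating by $T$, a subsequence of $c_n$ converges uniformly and weakly in $W^{1,2}$. The limit has energy at most $\ell^2$, so it is an axis of $A$ traversed at constant speed. The functional $I$ is continuous for this convergence, and equals $\langle v,\zeta\rangle$ on an axis. This proves (4.3).

Integrate (4.3) in $s$ and use (4.1) and (4.2). We obtain
$$|\pm\omega(\xi_{J_t},w)-t\langle v,\zeta\rangle|\le\varepsilon t+C_\varepsilon C+O(1),$$
which gives the result. ∎

## 5. Lengths in a handle

Let $\widehat G=\mathfrak g\rtimes G$ be the tangent group of $G$. An element $\widehat A$ is the $1$-jet of a path $A_s$ with $A_0=A$. For loxodromic $A$ put
$$\Theta(\widehat A)=\tfrac12\,\tfrac{d}{ds}\Big|_{s=0}\|\lambda(A_s)\|^2 .$$
This function is invariant under conjugation, but it is transcendental. We extract an algebraic condition from it by expanding along the sequence $A^nB$, an idea used by Bridgeman, Canary and Labourie [BCL] for Hitchin representations.

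Consider a pair $(\widehat A,\widehat B)$ with $A$ loxodromic. Conjugate it so that $A_s\in T$ and $|\alpha_i(A_s)|>1$ for all simple roots $\alpha_i$. Put
$$z_i=\alpha_i(A)^{-1},\qquad \kappa_i=\dot z_i/z_i .$$
Let $V_i$ be the $i$th fundamental representation of the universal cover of $G$, with highest weight $\varpi_i$. Choose a basis of weight vectors whose first two members have weights $\varpi_i$ and $\varpi_i-\alpha_i$. Let $B^{(i)}$ be the matrix of a lift of $B$. When $B_{11}^{(i)}\ne0$, put
$$c_i=B^{(i)}_{12}B^{(i)}_{21}\big/\big(B^{(i)}_{11}\big)^2 .$$

**Definition 5.1.** The pair is *admissible* if, for some numbering of the simple roots:

1. $|z_1|>|z_i|$ for all $i\ne1$;
2. all $B_{11}^{(i)}$ are non-zero, and $c_1\kappa_1\ne0$;
3. either $z_1\notin\mathbb R$, or both $z_1$ and $c_1\kappa_1$ are real.

**Proposition 5.2.** *If $(\widehat A,\widehat B)$ is admissible, there is an $n$ such that $A^nB$ is loxodromic and $\Theta(\widehat A^n\widehat B)\neq0$.*

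*Proof.* For $a\in T$ put $q=(\alpha_j(a)^{-1})_j$. On $V_i$, the operator $\varpi_i(a)^{-1}a$ is diagonal. Its entries are $1$, $q_i$, and monomials of degree at least two in $q$.

At $q=0$, the matrix $\varpi_i(a)^{-1}aB^{(i)}$ has rank one and the simple eigenvalue $B_{11}^{(i)}$. For small $q$ its largest eigenvalue is therefore holomorphic in $(q,B)$. By first order perturbation theory it equals
$$B^{(i)}_{11}\exp\big(c_iq_i+O(|q|^2)\big).$$

The logarithm of the spectral radius on $V_i$ is $\varpi_i\circ\lambda$. Taking $a=A_s^n$, we obtain
$$\lambda(A_s^nB_s)=n\lambda(A_s)+\nu(s)+\varepsilon_n(s),\qquad \nu=\sum_i\log|B_{11}^{(i)}|\;\alpha_i^\vee .$$
With $r=|z_1|<1$, the remainder satisfies, at $s=0$,
$$\varepsilon_n=O(r^n),\qquad \dot\varepsilon_n=n\operatorname{Re}(c_1\kappa_1z_1^n)\,\alpha_1^\vee+O(r^n).$$
In particular $A^nB$ is loxodromic for large $n$, and
$$\Theta(\widehat A^n\widehat B)=p(n)+n^2\langle\lambda(A),\alpha_1^\vee\rangle\operatorname{Re}(c_1\kappa_1z_1^n)+O(nr^n),$$
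where $p$ is a polynomial.

Suppose that this vanishes for all large $n$. Then $p=0$. Since $\langle\lambda(A),\alpha_1^\vee\rangle>0$, it follows that $\operatorname{Re}(c_1\kappa_1z_1^n/r^n)\to0$. This is impossible under conditions (2) and (3). ∎

**Lemma 5.3.**

1. *The pairs which are not admissible lie in a proper real algebraic subset of $\widehat G^2$.*
2. *Let $G$ be simple. There is a non-empty Zariski open set $O\subset\widehat G^2$ such that every pair in $O\cap\widehat G_{\mathbb R}^2$ with $A$ positive hyperbolic is admissible.*

*Proof.* Matrix entries of an irreducible representation do not vanish identically, and distinct roots are distinct linear forms on $\mathfrak a$. So the admissible pairs form a dense semialgebraic set, which proves (1).

For (2), require that $A$ be regular semisimple, that distinct roots take distinct values on it, and that no root have zero derivative at $\widehat A$. Require also that all $B_{11}^{(i)}B_{12}^{(i)}B_{21}^{(i)}$ be non-zero, for every choice of Weyl chamber. These conditions define a dense constructible set, which contains a suitable $O$. For real pairs with $A$ positive hyperbolic, the $z_i$ are then positive and distinct, and the $c_i\kappa_i$ are real and non-zero. ∎

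## 6. Main results

For a product $G'$ of simple factors of $G$, the group $\widehat{G'}$ and its product with its complex conjugate are connected and perfect. Let $g_0(G)$ exceed $(\dim G)^2$ and the numbers $g_1$ of Theorem 3.1 for all these groups. We assume that $g\ge g_0(G)$, and fix a non-empty open set $U\subset\mathcal T$.

### 6.1. The differentials of the energy

**Theorem 6.1.**

1. *Let $\rho\in\mathcal R^*$. The vectors $\xi_J(\rho)$, $J\in U$, span $T_\rho\mathcal R$ over $\mathbb R$ if and only if $\rho$ is $\mathbb R$-dense. The same holds for the $df_J$ in the real cotangent space.*
2. *If $G$ is simple and $\rho\in\mathcal H^*$, these vectors span $T_\rho\mathcal H$.*

*Proof.* By Proposition 2.4(1) we may take $U=\mathcal T$.

(1) If $\rho$ is not $\mathbb R$-dense, all the $\xi_J$ lie in $H^1(S,\mathfrak l_\rho)$ for a proper direct summand $\mathfrak l$ of $\mathfrak g$. A complementary summand has non-zero $H^1$, by its Euler characteristic. So the $\xi_J$ do not span.

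Let $\rho$ be $\mathbb R$-dense, and suppose that $w\ne0$ satisfies $\omega(\xi_J,w)=0$ for all $J$. The pairing is a sum over the simple factors. Discarding some factors, we may assume that every component $w_i$ is non-zero. A cocycle representing $w$ defines a homomorphism $\hat\rho:\pi\to\widehat G$.

We claim that $\hat\rho$ has real Zariski dense image. Its real Zariski closure $L$ surjects onto $G$. So $L\cap\mathfrak g$ is a real $G$-submodule of $\mathfrak g$, and hence a sum of simple ideals. If this sum omitted $\mathfrak g_i$, the image of $L$ in $\mathfrak g_i\rtimes G$ would be the graph of a continuous cocycle $G\to\mathfrak g_i$. By Whitehead's lemma that cocycle is a coboundary, giving $w_i=0$. The claim follows.

Apply Theorem 3.1 to the composite $F_g\to\pi\to\widehat G$, with $H$ the complexification of the real algebraic group $\widehat G$. By Lemmas 5.3(1) and 3.2, there is a system with first handles $(a,b)$ and $h_2$ such that

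- the pair $(\hat\rho(b),\hat\rho(a))$ is admissible, and
- $\rho(h_2)$ generates a Zariski dense subgroup of $G$.

By Proposition 5.2 there is an $n$ such that $\gamma=ab^n$, which is conjugate to $b^na$, has $\rho(\gamma)$ loxodromic and $\Theta(\hat\rho(\gamma))\ne0$. By (M1), $((ab^n,b),h_2,\dots)$ is a system. So $\gamma$ is a non-separating simple loop whose complement contains the handle $h_2$. Proposition 4.1 now gives $\omega(\xi_{J_t},w)\ne0$ for large $t$, a contradiction. Since $\omega$ is non-degenerate, the $\xi_J$ span.

(2) The form $\omega$ is non-degenerate on $T_\rho\mathcal H=H^1(S,(\mathfrak g_{\mathbb R})_\rho)$. For non-zero $w$ in this space, $\hat\rho$ takes values in $\widehat G_{\mathbb R}$. It is Zariski dense in $\widehat G$ by the same argument. Repeat the proof with $H=\widehat G$, using Lemma 5.3(2) and the fact that $\rho(b)$ is positive hyperbolic. ∎

### 6.2. Orbits

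Let $\mathcal L$ be the group generated by the rotations $R_J^\theta$ with $J\in U$.

**Theorem 6.2.** *The orbits of $\mathcal L$ in $\mathcal R^\circ$ are the sets $\mathcal R_c\cap\mathcal R^\circ$, $c\in\pi_1G$. If $G$ is simple, $\mathcal L$ acts transitively on $\mathcal H^*$.*

*Proof.* These sets are invariant, by Proposition 2.4(2) and continuity. Given $\rho$ in one of them, choose $J_1,\dots,J_N\in U$ such that the $\xi_{J_i}(\rho)$ form a basis of its tangent space. The map
$$(\theta_1,\dots,\theta_N)\longmapsto R_{J_1}^{\theta_1}\cdots R_{J_N}^{\theta_N}(\rho)$$
is a local diffeomorphism at $0$. So every orbit is open. The sets are connected by Lemmas 2.2 and 2.3, and hence each is a single orbit. ∎

**Remark 6.3.** Applying the theorem to $G^k$ gives multiple transitivity. Let $G$ be simple and $g\ge g_0(G^k)$. Consider $k$-tuples of $\mathbb R$-dense representations, no two of which differ by a real Lie group automorphism of $G$. By Goursat's lemma such a tuple is $\mathbb R$-dense in $G^k$. So $\mathcal L$ is transitive on the tuples with given topological invariants.

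### 6.3. Invariant subvarieties

**Definition 6.4.** A subvariety of $\mathcal R$ is *standard* if it equals $\mathcal R_c(G')\times\{\rho''\}$, where $G=G'\times G''$ and $\rho''$ has relatively compact image. Either factor may be trivial.

The Higgs field of such a $\rho''$ vanishes, so standard subvarieties are invariant under every $R_J$.

**Theorem 6.5.** *Let $Z\subset\mathcal R$ be an irreducible closed algebraic subvariety which meets $\mathcal R^*$ and is not standard. Then the set of $J$ for which $Z$ is invariant under $R_J$ lies in a proper real analytic subset of $\mathcal T$.*

*Proof.* Let $G''$ be the product of those $G_i$ for which the projection $Z\to\mathcal R(G_i)$ is constant, and let $G'$ be the product of the others. Then $Z=Z'\times\{\rho''\}$.

Suppose first that $\rho''$ does not have relatively compact image. Invariance under $R_J$ forces $\xi_J(\rho'')=0$, which is a real analytic condition on $J$. If it held for every $J$, the adjoint local system of $\rho''$ would underlie a polarizable complex variation of Hodge structure for every $J$ [S1, §4]. By [LL1, Theorem 1.2.12], a local system with this property and of rank less than $2\sqrt{g+1}$ is unitary. This is a contradiction.

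Otherwise $Z'$ is not a component of $\mathcal R(G')$. Let $Z'_0$ be the intersection of its smooth locus with $\mathcal R^*(G')$. Consider one of the finitely many closed conditions $[\rho_i]=[\tau\circ\rho_j]$ of Lemma 2.2. If it held on a non-empty open subset of $Z_0'$, the projection to $\mathcal R(G_i)$ would be both holomorphic and antiholomorphic there. It would then be constant, contrary to the definition of $G'$.

Hence $Z'_0$ contains an $\mathbb R$-dense point $\rho'$. Invariance under $R_J$ forces $\xi_J(\rho')$ to lie in the proper subspace $T_{\rho'}Z'$. This is a real analytic condition on $J$, and by Theorem 6.1 it does not hold identically. ∎

There are only countably many subvarieties defined over $\overline{\mathbb Q}$. We thus obtain Theorem B.

**Corollary 6.6.** *For $J$ outside a countable union of proper real analytic subsets of $\mathcal T$, every irreducible closed $\overline{\mathbb Q}$-subvariety of $\mathcal R$ which meets $\mathcal R^*$ and is invariant under $R_J$ is standard.* ∎

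### 6.4. The hypothesis on the genus

**Remark 6.7.** The statements fail for $g=2$ and $G=\mathrm{PGL}_3(\mathbb C)$. The hyperelliptic involution is holomorphic for every $J$, so its fixed locus in $\mathcal R$ is invariant under every $R_J$.

The group $\pi$ has index two in $\langle s_1,\dots,s_6\mid s_i^2=s_1\cdots s_6=1\rangle$. Send these generators to $x,x,y,y,z,z$, where $x,y,z$ are generic involutions in $G$. The restriction to $\pi$ is an $\mathbb R$-dense fixed point. The conjugacy class of an involution has dimension $4$, so the fixed locus has dimension $6\cdot4-2\cdot8=8$ at this point, whereas $\dim\mathcal R=16$.
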